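\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\ms}{\mathbf{M}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\e}{\epsilon}
\newcommand{\ov}{\overline}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{fact}[lem]{Fact}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{definition}
\newtheorem{ques}{Question}

\title[Persistent singular sets of almost full dimension]{Anisotropic minimizers have persistent singular sets of almost full dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

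\begin{document}
\begin{abstract}
We prove that Almgren's almost everywhere regularity theorem for elliptic integrands cannot be upgraded to a uniform dimension estimate, even for generic or real analytic integrands. For every $d\ge2$, every sufficiently large codimension and every $s<d$, we find an open set of elliptic integrands for which every $d$-dimensional minimizer, integral or mod $2$, is singular on a Cantor set of Hausdorff dimension greater than $s$. This holds in every non-zero homology class with a smooth representative, and for the Plateau problem with constant coefficients.
\end{abstract}
\maketitle

\section{Introduction}
An anisotropic energy charges each piece of a surface according to its position and its tangent plane. Almgren \cite{A68} identified ellipticity as the condition under which such energies have a regularity theory (see also \cite[Chapter 5]{F}):
\begin{quote}
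\emph{A $d$-dimensional minimizer of a smooth elliptic integrand, mod $2$ or of multiplicity one, is smooth outside a closed set of $d$-dimensional measure zero.}
\end{quote}
Much more is true in two special cases \cite{F70,A00,SSA}:
\begin{quote}
\emph{If the integrand is area, or if the minimizer is a hypersurface, then the singular set has Hausdorff dimension at most $d-2$.}
\end{quote}
For general integrands in higher codimension, measure zero is still the best estimate in the literature; see \cite[Section 1]{DR}. For the parallel problem about maps, Evans \cite{E} proved almost everywhere regularity of quasiconvex minimizers. Their singular sets have dimension less than $d$, by Kristensen--Mingione \cite{KM} for Lipschitz minimizers and by De Filippis--Kristensen--Mingione--Strong \cite{DKMS} without that assumption. Guerra--Tione \cite{GT} recently showed that a strongly polyconvex functional can have a singular minimizer already when $d=2$.

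There are two standard ways to hope for better behavior. One is to assume real analytic data: the known fractal singular sets of stable or area-minimizing submanifolds \cite{S,L25} all occur in specially built smooth metrics. The other is to assume generic data, as in White's theorem \cite{W85,W19}:
\begin{quote}
\emph{For a generic Riemannian metric, two-dimensional area-minimizers are smooth in every codimension.}
\end{quote}
Liu \cite{L22,L26} proved that this fails for $d\ge3$, by constructing singular sets that persist on open sets of metrics. They have dimension at most $d-3$. This leaves the following question about Almgren's theorem.

\begin{ques}\label{q}
Do minimizers of generic elliptic integrands, or of real analytic ones, have singular sets of dimension at most $d-2$? Is there any bound less than $d$ that depends only on the dimension and the codimension?
\end{ques}

We answer both parts in the negative. Throughout, $d\ge2$ is the dimension of the minimizer, $c$ is its codimension, and the coefficient group is either $\Z$ or $\Z/2\Z$. Integrands are smooth and even, and carry the $C^3$ topology. The integer $c_0(d)$ below depends only on $d$.

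\begin{thm}\label{t1}
Let $c\ge c_0(d)$ and $s<d$. Let $M^{d+c}$ be a closed manifold and let $[\Sigma]$ be a non-zero $d$-dimensional homology class with a connected smoothly embedded representative. There is a non-empty open set of elliptic integrands on $M$ for which every minimizer in $[\Sigma]$ is a Lipschitz submanifold of multiplicity one, whose singular set is a Cantor set of Hausdorff dimension strictly between $s$ and $d$.
\end{thm}

We will have $c_0(d)>d$. So by Thom's theorem \cite{T}, general position and tubing, Theorem \ref{t1} applies to every non-zero mod $2$ class. The phenomenon does not need the integrand to depend on position.

\begin{thm}\label{t2}
Let $c\ge c_0(d)$ and $s<d$. There are a non-empty open set of constant coefficient elliptic integrands on $\R^{d+c}$, and a non-empty $C^1$-open set of smooth embeddings $S^{d-1}\to\R^{d+c}$, with the following property. For each such integrand and boundary, every solution of the Plateau problem is singular on an interior Cantor set of Hausdorff dimension strictly between $s$ and $d$. Near this set it is a Lipschitz graph of multiplicity one.
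\end{thm}

Polynomials are dense in both open sets, which gives the analytic case.

\begin{cor}\label{c}
In Theorem \ref{t2}, the integrand can be taken to be a polynomial in the Pl\"ucker coordinates of the unit tangent $d$-vector, and the boundary a polynomial embedding of $S^{d-1}$.
\end{cor}

In particular, the anisotropic analogues of the bound $d-2$ and of White's theorem both fail, already for surfaces. Since our minimizers have multiplicity one, Almgren's theorem applies to them, and its conclusion is optimal on the scale of Hausdorff dimension.

\subsection{Plan of our proof}
We use the strategy of \cite{L22}. There a singular set is inserted by hand, and the geometry is tailored so that the result is the only minimizer. After a perturbation, $\e$-regularity pins the new minimizer on a collar around the singular set, and an explicit competitor then determines what happens inside. In \cite{L22} this is done once. We make it reproduce its own hypothesis at smaller scales, so that it can be repeated forever. We need four things.
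\begin{enumerate}
\item A Lipschitz graph that is singular on a Cantor set of large dimension.
\item An elliptic integrand for which this graph is the only minimizer.
\item Persistence of the Cantor set under perturbations.
\item A way to insert the graph into a given homology class.
\end{enumerate}

For (1), exact self-similarity is unsuitable: different pieces would share tangent planes, and the Gauss image would be branched. We add a variable $z$ that records the piece we came from, as in the passage from a branched manifold to a solenoid \cite{Wi}. The tangent planes of the resulting family of graphs then fill a smooth $(d+1)$-dimensional manifold.

For (2), we build the integrand around this Gauss image, in the tradition of \cite{SY,MS,GT}. The minimizing property is certified by an energy-non-increasing retraction, as in Lawlor's method \cite{La}, and ellipticity by sums of projections, as in \cite{Mo}. Both certificates ignore orientations.

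The main new point is (3). We make the integrand $\mu$ times stiffer on the tangent planes of the outer part of each collar than on those of its inner part. The stiff part shields the interior: the excess energy drops by a factor $C/\log\mu$ across the collar. For large $\mu$ this beats the loss caused by rescaling.

For (4), we glue integrands along a common retraction and make them large far away, following Zhang \cite{Z} and \cite{L22}.

\subsection{Overview of the paper}
Section \ref{s2} collects definitions and the regularity theory that we quote. Sections \ref{s3}, \ref{s4} and \ref{s5} achieve (1), (2) and (3). Section \ref{s6} achieves (4) and proves the theorems. Section \ref{s7} contains remarks.

\section{Basic definitions}\label{s2}
\subsection{Chains and integrands}
A \emph{chain} is a $d$-dimensional integral current, or a rectifiable flat chain mod $2$. In the second case, statements about orientation should be ignored. The mass is $\ms$. A point of the support is \emph{singular} if the chain is not a multiple of a smooth submanifold near it.

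An \emph{integrand} is a smooth positive function $F(p,\xi)$ of a point $p$ and a non-zero simple $d$-vector $\xi$ at $p$, with $F(p,t\xi)=|t|F(p,\xi)$. Its energy is $\FF(T)=\int F(p,\vec T)\,d\|T\|$. Norms of integrands are computed on unit $d$-vectors. A chain is \emph{minimizing in} a convex open set $W$ if adding a cycle compactly supported in $W$ never lowers the energy.

Points of $\R^{d+c}$ are written $(x,y)$, and $B_r\subset\R^d$ is the open ball of radius $r$ about $0$. We put $dx=dx_1\wedge\dots\wedge dx_d$ and $J(\xi)=|dx(\xi)|$. The part of a chain \emph{over} $D\subset\R^d$ is its restriction to $D\times\R^c$. A \emph{homothety} is a map $p\mapsto rp+b$ with $r>0$.

\subsection{Ellipticity}
Let $\dist$ denote the distance between unoriented $d$-planes, and let $P^*$ be the unit covector dual to a plane $P$.

\begin{defn}\label{dell}
An integrand is \emph{elliptic by projections} if there is $\kappa>0$ such that, at each point and for each plane $P$, there are finitely many simple $d$-covectors $\eta_i$ with
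\begin{equation}\label{ell}
F(\xi)\ge\sum_i|\eta_i(\xi)|+\kappa\dist(\xi,P)^2
\end{equation}
for all unit simple $\xi$, with equality at $P$.
\end{defn}

Riemannian area has this property. It is preserved by multiplying with positive functions and by gluing with partitions of unity.

\begin{lem}\label{lell}
Such an integrand is elliptic in Almgren's sense for both coefficient groups. That is, for some $\kappa'>0$, each frozen integrand satisfies $\FF(S)-\FF(D)\ge\kappa'(\ms(S)-\ms(D))$ whenever $D$ is a flat disc and $\partial S=\partial D$. Moreover, Definition \ref{dell} is a $C^2$-open condition.
\end{lem}
\begin{proof}
Let $D$ be parallel to $P$. A simple covector $\eta$ is the pullback of $dx$ by a linear map to $\R^d$, and this map sends $S$ and $D$ to the same chain. Hence $\int|\eta(\vec S)|\,d\|S\|\ge|\eta(P)|\ms(D)$. Applying this to the $\eta_i$ and to $P^*$ gives
\[
\FF(S)-\FF(D)\ge\kappa\int\dist(\vec S,P)^2\,d\|S\|\ge\kappa'\int(1-|P^*(\vec S)|)\,d\|S\|\ge\kappa'(\ms(S)-\ms(D)).
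\]

For openness, let $L=t(\mathrm{id}+B)$, where $B$ vanishes on $P$ and maps $P^\perp$ to $P$. Then $L$ sends the graph of $Y:P\to P^\perp$ to a graph of slope $Y+O(|Y|^2)$, and multiplies its projected volume by $t^d\det(\mathrm{id}+BY)$. So if $F'$ is $\e$-close to $F$ in $C^2$, we can choose $L=\mathrm{id}+O(\e)$ so that $F\circ L$ and $F'$ have the same $1$-jet at $P$. Then $F'\ge F\circ L-C\e\dist(\cdot,P)^2$, and $F\circ L$ satisfies \eqref{ell} at $P$ with constant $\kappa/2$.
\end{proof}

From now on, \emph{elliptic} means elliptic by projections.

\subsection{Compactness and regularity}
We quote the following consequence of Almgren's theory.

\begin{fact}\label{freg}
Let $F$ be elliptic and $F_n\to F$ in $C^3$. Let $T_n$ be chains whose masses and boundary masses are bounded.
\begin{enumerate}
\item A subsequence converges to a chain $T$, and $\FF$ is lower semicontinuous on every open set along it.
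\item Where $T_n$ has no boundary and is $F_n$-minimizing, its mass in a small ball of radius $r$ centered on its support is at least $C^{-1}r^d$.
\item Suppose also that $\FF_n(T_n)\to\FF(T)$. In any open set as in \textup{(2)}, the supports converge locally in Hausdorff distance. Near a point where $T$ is a smooth submanifold of multiplicity one, so is $T_n$ for large $n$, and these submanifolds converge in $C^1$.
\end{enumerate}
\end{fact}

For (1) and (2), see \cite[4.2.17, 4.2.26, 5.1.5, 5.1.6]{F}. In (3), lower semicontinuity of $\FF-\kappa''\ms$ for small $\kappa''>0$ gives $\|T_n\|\to\|T\|$, and then (2) gives convergence of supports. The last assertion is the $\e$-regularity theorem \cite{A68}, \cite[5.3.14, 5.3.21]{F}, \cite{SS}. Its threshold and its $C^{1,\alpha}$ estimate depend only on the dimensions, the ellipticity constant, and the lower and $C^3$ bounds for the integrand.

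\section{Construction of singular sets}\label{s3}
\subsection{The Cantor set and the extra variable}
We may assume $d-1<s<d$. Choose maps $S_i(x)=p_i+\lambda x$, $1\le i\le k$, such that the balls $S_i(\ov B_{10})$ are disjoint and lie in $B_1$. Then $k(10\lambda)^d<1$. By placing the $p_i$ on a grid we can have $k\ge C(d)^{-1}\lambda^{-d}$. So for small $\lambda$,
\begin{equation}\label{dim}
s<\frac{\log k}{\log(2/\lambda)}<\frac{\log k}{\log(1/(2\lambda))}<d.
\end{equation}
For a word $\ii=(i_1,\dots,i_n)$, put $S_\ii=S_{i_1}\circ\dots\circ S_{i_n}$. Define
\[
K=\bigcap_n\bigcup_{|\ii|=n}S_\ii(\ov B_{10}).
\]
For $\rho\ge1$, the set $B_\rho\setminus K$ is an increasing union of connected sets, hence connected.

Let $I=(-2,2)$, and choose injective affine maps $\phi_i:I\to(-\frac12,\frac12)$ with disjoint images. On $\D=(B_{10}\setminus K)\times I$, define the partial map
\[
\tau(S_ix,z)=(x,\phi_i(z)),\qquad(x,z)\in\D.
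\]
It is an injective local diffeomorphism. Let $\X$ be its space of orbits, and let $[x,z]$ be the orbit of $(x,z)$.

\begin{fact}
The space $\X$ is a smooth $(d+1)$-manifold, covered by the two charts
\[
O_1=(B_{10}\setminus\ov B_1)\times I,\qquad O_2=\Big(B_2\setminus\bigcup_iS_i(\ov B_2)\Big)\times I.
\]
The image $\X_0$ of $(\ov B_9\setminus K)\times[-1,1]$ is compact.
\end{fact}
\begin{proof}
Only finitely many forward iterates of $\tau$ are defined on a given compact subset of $\D$. The graph of each iterate is the intersection of $\D\times\D$ with the graphs of finitely many affine maps. So the orbit relation is closed, and $\X$ is Hausdorff. No point of $O_1$ is in the domain of $\tau$, and a point with a forward iterate in $O_2$ lies over $\bigcup S_i(B_2)$. Thus each chart meets an orbit at most once. The last point of an orbit lies in $O_1\cup O_2$. Finally, $\X_0$ is also the image of the compact set $(\ov B_9\setminus\bigcup S_i(B_9))\times[-1,1]$.
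\end{proof}

Fix a compact neighborhood $\X_1$ of $\X_0$. For $\alpha=1,2$ choose compact $Q_\alpha$ and open $U_\alpha$ with $Q_\alpha\subset U_\alpha\Subset O_\alpha$. We require that $Q_1\cup Q_2\supset\X_1$ and $Q_1\supset\{\frac32\le|x|\le9\}\times[-1,1]$. Choose $\chi_\alpha\in C_c^\infty(O_\alpha)$ equal to $1$ on $U_\alpha$.

\subsection{Admissible functions}
We write $\nabla$ for the gradient in $x$ alone. Call a bounded function $f$ on $B_{10}\times I$ \emph{admissible} if it is smooth on $\D$, Lipschitz in $x$, and
\[
f(S_ix,z)=\lambda f(x,\phi_i(z))+b_i
\]
for some constants $b_i$. Then $\nabla f$ is a smooth map $\X\to\R^d$. The coordinates $x_j$ are admissible.

For $\varphi\in C_c^\infty(O_\alpha)$, put $\widehat\varphi(q)=\lambda^n\varphi(\tau^nq)$ if $\tau^nq\in O_\alpha$ for some $n\in\Z$, and $\widehat\varphi(q)=0$ otherwise. Only $n\ge-1$ can occur. Thus $\widehat\varphi$ is a uniformly convergent sum of smooth functions with disjoint supports and uniformly bounded $x$-gradients. It is admissible with $b_i=0$. On $\X$, the map $\nabla\widehat\varphi$ equals $\nabla\varphi$ in $O_\alpha$ and vanishes elsewhere.

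\begin{lem}\label{lV}
There is a smooth vector field $V$ on $B_{10}\setminus K$ with $V(S_ix)=\lambda V(x)$ and $\operatorname{div}V=d$.
\end{lem}
\begin{proof}
Since $d\ge2$, a constant vector is the divergence of a skew-symmetric matrix field. Cutting off such fields gives a divergence-free $Z\in C_c^\infty(B_1;\R^d)$ with $Z=-p_i$ on $S_i(B_{10})$. Put
\[
V(x)=x+\sum_\ii\lambda^{|\ii|}Z(S_\ii^{-1}x).
\]
The sum is locally finite off $K$. At the point $S_ix$, the empty word contributes $-p_i$, the words starting with $i$ contribute $\lambda(V(x)-x)$, and the others contribute $0$.
\end{proof}

For $v\in\R^d$ and a given index $j$, let $v'$ be the component of $v$ orthogonal to $e_j$. Put $\mathcal C_j=\{v:|v'|\le v_j/4\}$.

\begin{lem}\label{lcore}
There are open sets $\Theta_a\subset U_{\alpha(a)}$ that cover $\X_1$, whose number is bounded in terms of $d$, and admissible functions $f_{a,j}$, $1\le j\le d$, such that
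\[
\nabla f_{a,j}\in\mathcal C_j\text{ on }\X,\qquad\nabla f_{a,j}=0\text{ on }\Theta_a,\qquad\nabla f_{a,j}=e_j\text{ off }U_{\alpha(a)}.
\]
\end{lem}
\begin{proof}
On $\R^{d+1}$, put $\beta=(\frac1{10}-\frac18|(x',z)|-\frac12|x_j|)_+$ and $\varphi=\max(-\beta,\min(x_j,\beta))$. Almost everywhere, $e_j-\nabla\varphi$ is $0$, or $e_j$, or $\frac32e_j+v'$ with $|v'|\le\frac18$. All these lie in the convex cone $\mathcal C_j$. Mollifying gives $\varphi_j\in C_c^\infty((-1,1)^{d+1})$ with $e_j-\nabla\varphi_j\in\mathcal C_j$ everywhere, and with $\nabla\varphi_j=e_j$ on $(-\frac1m,\frac1m)^{d+1}$ for some integer $m=m(d)$.

For small $\rho$, cover $Q_\alpha$ by those cubes $g+(-\frac\rho m,\frac\rho m)^{d+1}$, $g\in\frac\rho m\Z^{d+1}$, that meet it. The $m$ times larger cubes still lie in $U_\alpha$. Sort the centers into $(2m)^{d+1}$ classes modulo $2\rho\Z^{d+1}$. For each class $a$, let $\Theta_a$ be the union of its small cubes. The functions $\rho\varphi_j((\cdot-g)/\rho)$ in one class have disjoint supports. Let $\varphi_{a,j}$ be their sum, and put $f_{a,j}=x_j-\widehat{\varphi_{a,j}}$.
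\end{proof}

\subsection{The model}
Choose $\rho_a\in C_c^\infty(\Theta_a)$ with $\sum\rho_a=1$ near $\X_1$, and $\psi_a\in C_c^\infty(\Theta_a)$ equal to $1$ near the support of $\rho_a$.

\begin{defn}
Let $(x,z)\mapsto u_z(x)\in\R^c$ have the following components, padded by zeros:
\begin{enumerate}
\item the \emph{quadratic} components $\widehat{\chi_\alpha x_ix_j}$, $i\le j$, and $\widehat{\chi_\alpha zx_j}$;
\item the \emph{monotone} components $f_{a,j}$;
\item the components $g_{a,j}=\widehat{\rho_aV_j}$ and $h_{a,j}=\widehat{\psi_ax_j}$.
\end{enumerate}
Define $\Gamma:\X\to\R^{c\times d}$ by $\Gamma([x,z])=Du_z(x)$. Put $\K=\Gamma(\X_0)$ and $\Ss=\Gamma(\X_1)$.
\end{defn}

The number of components is at most some $c_0(d)>d$ that does not depend on $s$. For suitable vectors $b_i\in\R^c$ we have
\begin{equation}\label{self}
u_z(S_ix)=\lambda u_{\phi_i(z)}(x)+b_i.
\end{equation}
At a point $(\bar x,\zeta)$ of $U_\alpha$, the quadratic rows of $\Gamma$ belonging to $\alpha$ are
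\begin{equation}\label{rows}
\bar x_ie_j+\bar x_je_i\qquad\text{and}\qquad\zeta e_j.
\end{equation}

\subsection{Minors on the Gauss image}
Let $\m(Y)$ be the vector of all entries and all $2\times2$ minors of a matrix $Y$.

\begin{lem}\label{lL}
The map $\Gamma$ embeds $\X_1$. For each $a$ there is a linear combination $L_a$ of $2\times2$ minors such that
\[
L_a(Y-X)\ge|Y-X|^2\qquad\text{for }X\in\Gamma(\Theta_a\cap\X_1),\ Y\in\Ss.
\]
\end{lem}
\begin{proof}
Let $\alpha=\alpha(a)$. For $l\ne i$, the rows of $x_i^2$ and $x_ix_l$ in \eqref{rows} have minor $2\bar x_i^2$ in columns $i,l$. The rows of $zx_1$ and $zx_2$ have minor $\zeta^2$ in columns $1,2$. These rows are linear in $(\bar x,\zeta)$, so some combination $L'$ of minors satisfies
\begin{equation}\label{near}
L'(\Gamma(q)-\Gamma(q'))=|q-q'|^2\qquad\text{for }q,q'\in U_\alpha.
\end{equation}
Let $L''$ be the minor of the rows of $f_{a,1}$ and $f_{a,2}$ in columns $1,2$. If $q'\in\Theta_a$, then $L''(\Gamma(q)-\Gamma(q'))=L''(\Gamma(q))$. By Lemma \ref{lcore}, this is non-negative, and it equals $1$ for $q\notin U_\alpha$.

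So for large $C$, the form $L'+CL''$ evaluated at $\Gamma(q)-\Gamma(q')$ is at least $|q-q'|^2$ for $q\in U_\alpha$, and at least $1$ for other $q\in\X_1$. This gives injectivity and, after scaling, the inequality. By \eqref{rows}, $\Gamma$ is an immersion.
\end{proof}

\begin{lem}\label{lhull}
If $\m(Y)$ lies in the convex hull of $\m(\K)$, then $Y\in\K$.
\end{lem}
\begin{proof}
Write $\m(Y)=\int\m(\Gamma)\,d\nu$ for a probability measure $\nu$ on $\X_0$. Let $Y^f$ be the row of $Y$ belonging to a component $f$. Then
\[
Y^f=\int\nabla f\,d\nu,\qquad Y^f\wedge Y^g=\int\nabla f\wedge\nabla g\,d\nu.
\]
Since $V=\lambda V\circ\tau$, we have $g_{a,j}=\rho_aV_j$ on $\D$. Hence $\sum_{a,j}\partial_jg_{a,j}=d$ on $\X_0$. For $l\ne j$, the function $\partial_jg_{a,j}$ is the $(j,l)$ entry of $\nabla g_{a,j}\wedge\nabla h_{a,l}$. Integrating, we find $g=g_{a,j}$ and $h=h_{a,l}$ with $Y^g\wedge Y^h\ne0$.

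The gradients of $g$ and $h$ vanish off $\Theta_a$, while that of $f=f_{a,1}$ vanishes on $\Theta_a$. So $Y^f\wedge Y^g=Y^f\wedge Y^h=0$, which forces $Y^f=0$. Thus $\int\partial_1f\,d\nu=0$, and by Lemma \ref{lcore}, $\nu$ is concentrated on $U_{\alpha(a)}$. Now \eqref{near} gives
\[
\iint|q-q'|^2\,d\nu\,d\nu=2\Big(\int L'(\Gamma)\,d\nu-L'(Y)\Big)=0.
\]
So $\nu$ is a point mass.
\end{proof}

\subsection{Rigidity and unique continuation}
Put $A_t=\{t<|x|<5\}$ and $A=A_2$. For $\mu>1$, fix a smooth non-decreasing \emph{weight} $w$ with $w=1$ on $[0,3]$ and $w=\mu$ on $[4,\infty)$. We also write $w$ for $w(|x|)$. A map of the form $\sigma(x)=(rx+b,\zeta)$, with constants $r,\zeta\in\R$ and $b\in\R^d$, will be called \emph{special}.

\begin{lem}\label{lkorn}
Let $u$ be Lipschitz on a connected open set $D\subset\R^d$. Let $q:D\to U_\alpha$ be measurable, and put $R=Du-\Gamma(q)$.
\begin{enumerate}
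\item If $R=0$, then $q$ is special.
\item If $D=A$, there is a special $\sigma$ with $\int_Aw|q-\sigma|^2\le C(d)\int_Aw|R|^2$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $q=(\bar x,\zeta)$. The rows of $Du$ are curl-free. By \eqref{rows}, the distributions
\[
\partial_l\bar x_i,\qquad\partial_i\bar x_i-\partial_l\bar x_l\quad(l\ne i),\qquad\nabla\zeta
\]
are therefore linear combinations of first derivatives of $R$. Put $r=\partial_1\bar x_1$ and $B_{il}=\partial_l\bar x_i-r\delta_{il}$. Then $B$ is such a combination too, and $\partial_lr=\partial_iB_{il}-\partial_lB_{ii}$ for $i\ne l$. This proves (1).

For (2), we use Ne\v cas' inequality \cite{N} on a smooth bounded connected domain:
\[
\inf_{\gamma\in\R}\|f-\gamma\|_{H^{-n}}\le C\|\nabla f\|_{H^{-n-1}},\qquad n=0,1.
\]
The shells $A_t$, $2\le t\le4$, are uniformly diffeomorphic, so one constant works for all of them. Apply the inequality first to $r$, and then to $\bar x-r_0x$ and $\zeta$, where $r_0$ is the constant found for $r$. We get special maps $\sigma_t$ with $\|q-\sigma_t\|_{L^2(A_t)}\le C\|R\|_{L^2(A_t)}$.

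Special maps form a finite-dimensional space. Comparing on $A_4$, we may therefore replace every $\sigma_t$ by $\sigma_4$. Each non-empty superlevel set of $w$ in $A$ is one of the $A_t$. Squaring and integrating over the levels gives (2).
\end{proof}

\begin{lem}\label{luc}
Let $|z|\le1$ and $2\le\rho\le9$. Let $u$ be Lipschitz on $B_\rho$ with $Du\in\Ss$ almost everywhere. If $u=u_z$ on a non-empty open set, then $u=u_z$ on $B_\rho$.
\end{lem}
\begin{proof}
Write $Du=\Gamma(q)$ with $q\in\X_1$. Let $O$ be the interior of $\{u=u_z\}\setminus K$. Suppose that $O\ne B_\rho\setminus K$. Then $O$ has a boundary point in $B_\rho\setminus K$. Choose a small ball $B'$ about this point on which $q_z(x)=[x,z]$ stays in one $\Theta_a$. In the chart $U_{\alpha(a)}$ the map $q_z$ is given by an iterate of $\tau$, so it is special.

Choose $x^0\in O$ very close to the center of $B'$. Let $r$ be the radius of the largest ball about $x^0$ contained in $O$, and let $x^1\notin O$ lie on its boundary. As $d\ge2$, some index $j$ has $|x^1_j-x^0_j|\le r/\sqrt2$. The lens
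\[
D=\{x^0+v:|v'|<4(r-|v_j|)\}\subset B'
\]
then contains $x^1$.

Let $f$ be the component of $u$ corresponding to $f_{a,j}$. Since $\nabla f\in\mathcal C_j$, it is non-decreasing along every vector $v$ with $|v'|\le4v_j$. Hence $f(x^0-re_j)\le f\le f(x^0+re_j)$ on $D$. The two bounds agree, because $u=u_z$ at both points and $f_{a,j}(\cdot,z)$ is constant on $B'$.

So $\nabla f=0$ on $D$, which forces $q\in U_{\alpha(a)}$ almost everywhere on $D$. By Lemma \ref{lkorn}(1), $q$ is special on $D$. It agrees with $q_z$ near $x^0$, hence on all of $D$. Thus $u=u_z$ on $D$, and $x^1\in O$, a contradiction.
\end{proof}

\section{Making the model minimizing}\label{s4}
\subsection{A polyconvex function}
Extend $w(|x|)$ from $U_1$ to a smooth function $w\ge1$ on $\X$. Near $\K$ the set $\Ss$ is a smooth submanifold. For $Y$ near $\K$, let $\Gamma(q(Y))$ be the nearest point of $\Ss$, and put
\begin{equation}\label{G1}
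G_1(Y)=w(q(Y))\,|Y-\Gamma(q(Y))|^2.
\end{equation}

\begin{lem}\label{lG}
There is a smooth $G\ge0$ on $\R^{c\times d}$ such that $G=G_1$ near $\K$ and $\{G=0\}\subset\Ss$. For some $\kappa>0$, the function $G(Y)-\kappa|Y|^2$ is a Lipschitz convex function of $\m(Y)$.
\end{lem}
\begin{proof}
Let $X\in\K\cap\Gamma(\Theta_a)$. For $Y$ in a fixed small compact neighborhood of $\K$, put $Y'=\Gamma(q(Y))$. Lemma \ref{lL} gives $L_a(Y-X)\ge\frac12|Y'-X|^2-C|Y-Y'|^2$. So for small $\e,\kappa>0$,
\[
G_1(Y)+\e L_a(Y-X)\ge2\kappa|Y-X|^2.
\]
Note that $G_1$ and $DG_1$ vanish at $X$. We may move $X$ slightly if we replace $2\kappa$ by $\kappa$: use Taylor's theorem for $Y$ near $X$, and continuity for the other $Y$. Hence there is a compact neighborhood $\N$ of $\K$ such that each $X\in\N$ has an index $a$ with
\[
G_1(Y)\ge G_1(X)+DG_1(X)(Y-X)-\e L_a(Y-X)+\kappa|Y-X|^2\quad\text{for }Y\in\N.
\]
Let $\widetilde G_1(Y)$, for arbitrary $Y$, be the supremum of the right side over $X\in\N$. Then $\widetilde G_1=G_1$ on $\N$, and $\widetilde G_1-\kappa|Y|^2$ is a Lipschitz convex function of $\m(Y)$.

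Mollify the distance to the convex hull of $\m(\K)$ and subtract a small constant. By Lemma \ref{lhull}, we obtain a smooth Lipschitz convex $g$ with $g\circ\m<0$ on $\K$, and with $g\circ\m\ge C^{-1}(1+|\m|)$ outside the interior of $\N$. Put $G_2=\kappa|Y|^2+C_*\,g(\m(Y))$. For large $C_*$ we have $G_2<-1$ on $\K$, and $G_2>\max(\widetilde G_1,0)+1$ outside the interior of $\N$.

Let $\vartheta$ be smooth, convex and even, with $\vartheta(t)=|t|$ for $|t|\ge1$. Define
\[
G=\tfrac12(\widetilde G_1+G_2)+\tfrac12\vartheta(\widetilde G_1-G_2).
\]
This regularized maximum is convex and non-decreasing in its two arguments, and it commutes with adding a constant to both. It is at least their maximum, equals $G_1$ near $\K$, and equals $G_2$ near the complement of the interior of $\N$. The assertions follow.
\end{proof}

In particular, for each $X$ there is an affine function $\ell_X$ of $\m(Y)$, with locally bounded coefficients, such that
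\begin{equation}\label{supp}
G(Y)\ge\ell_X(Y)+\kappa|Y-X|^2,\qquad\ell_X(X)=G(X).
\end{equation}

\subsection{The integrand}
A unit simple $\xi$ with $J(\xi)>0$ spans the graph of a matrix $Y(\xi)$, its \emph{slope}. Choose $\theta>0$ so that $J>3\theta$ on all planes with slope in $\N$. Let $\Phi$ be a smooth convex function on $[0,1]$ that is constant on $[0,\theta]$, has $\Phi''>0$ on $(\theta,3\theta)$, and equals $t$ for $t\ge3\theta$. Let $\widetilde G\ge0$ be a smooth function of unoriented planes that equals $J\cdot G(Y)$ where $J\ge\theta$. On unit simple vectors, define
\[
F=\Phi(J)+\delta\widetilde G.
\]

\begin{lem}\label{lF}
For small $\delta>0$, the constant coefficient integrand $F$ is elliptic.
\end{lem}
\begin{proof}
Fix a plane $P$. Let $\alpha t+\beta$ be the tangent line to $\Phi$ at $t=J(P)$. Then $\alpha,\beta\ge0$.

Suppose first that $J(P)\le2\theta$. Then $\beta$ has a positive lower bound. As in the proof of Lemma \ref{lell}, there is a simple covector $\eta=\beta P^*+O(\delta)$ such that $|\eta|$ and $\beta+\delta\widetilde G$ have the same $1$-jet at $P$. Since $1-|P^*|\ge C^{-1}\dist(\cdot,P)^2$,
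\[
F\ge\alpha J+\beta+\delta\widetilde G\ge|\alpha\,dx|+|\eta|+(\beta/C-C\delta)\dist(\cdot,P)^2,
\]
with equality at $P$.

Suppose now that $J(P)\ge2\theta$. Then $\alpha$ has a positive lower bound, and $\Phi(t)-\alpha t-\beta\ge\gamma_0>0$ on $[0,\theta]$, uniformly in $P$. Let $X$ be the slope of $P$. We have $\ell_X(Y(\xi))=\omega(\xi)/dx(\xi)$, where $\omega$ is a bounded combination of $dx$ and of the monomials $\nu_1,\dots,\nu_n$ that contain one or two factors $dy$. Thus
\[
\alpha\,dx+\delta\omega=\frac{\alpha'}n\sum_l(dx+t_l\nu_l),\qquad\alpha'=\alpha+O(\delta),\quad t_l=O(\delta).
\]
If $\nu_l$ has one factor $dy$, then $dx+t_l\nu_l$ is simple. If it has two, then $dx+t_l\nu_l$ is the average of two simple covectors within $O(\sqrt\delta)$ of $dx$, by the identity
\[
dx_i\wedge dx_j+\e\e'\,dy_a\wedge dy_b=\tfrac12\sum_\pm(dx_i\pm\e\,dy_a)\wedge(dx_j\pm\e'dy_b).
\]
So $\alpha\,dx+\delta\omega=\sum\eta_i$, where each $\eta_i$ is a positive multiple of a simple covector within $O(\sqrt\delta)$ of $dx$.

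On $\{J\ge\theta\}$ all the $\eta_i$ have the sign of $dx$, so $\sum|\eta_i|=\alpha J+\delta J\ell_X(Y)$. By \eqref{supp},
\[
F\ge\sum|\eta_i|+|\beta P^*|+\delta\kappa\theta|Y-X|^2
\]
there, with equality at $P$. On $\{J\le\theta\}$ we have $\sum|\eta_i|\le\alpha J+O(\sqrt\delta)$, so $F\ge\sum|\eta_i|+|\beta P^*|+\gamma_0/2$. This proves \eqref{ell}.
\end{proof}

By construction $F\ge J$, with equality exactly on the planes whose slope lies in $\{G=0\}$. A graph with slopes in $\N$ has energy $\int(1+\delta G(Du))$.

\subsection{Chains of zero excess}
Let $T$ have bounded support and no boundary over a ball $D\subset\R^d$, and suppose that it projects onto $D$ with degree one. For Borel sets $D'\subset D$, define the \emph{excess}
\[
E(T,D')=\FF\big(T\text{ over }D'\big)-|D'|.
\]
Since $F\ge J$, this is a non-negative measure. It vanishes on $B_9$ for the graph of $u_z$, $|z|\le1$.

\begin{lem}\label{lzero}
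If $E(T,D)=0$, then over $D$ the chain $T$ is the multiplicity one graph of a Lipschitz map $u$ with $Du\in\Ss$ almost everywhere.
\end{lem}
\begin{proof}
Almost every tangent plane has slope in $\Ss$. By the area formula, almost every fiber meets $T$ in a single point $(x,u(x))$, with multiplicity one. Slice $T$ over a line parallel to a coordinate axis. For almost every line and almost every $x,x'$ on it, the part over $[x,x']$ is a $1$-chain joining $(x,u(x))$ to $(x',u(x'))$, of mass at most $C|x-x'|$. Hence $u$ has a Lipschitz representative, and $T$ is its graph.
\end{proof}

\section{The Cantor set is persistent}\label{s5}
\subsection{Good pairs}
Fix $\Lambda$ with $|u_z|\le\Lambda/4$ for all $|z|\le1$, and put
\[
W=B_7\times\{|y|<\Lambda\},\qquad H_i(x,y)=(S_ix,b_i+\lambda y).
\]
By \eqref{self}, $H_i$ maps the graph of $u_{\phi_i(z)}$ into that of $u_z$. Also $H_i(\ov W)\subset B_1\times\{|y|<\Lambda/2\}$. We use the same letter for a homothety and for the map it induces on $\R^d$. The \emph{pullback} of a pair $(F',T)$ by a homothety $H$ consists of the integrand $F'(Hp,\xi)$ and the restriction of $H^{-1}_\#T$ to $W$.

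\begin{defn}
Given $\delta_0,\e>0$, a pair $(F',T)$ on $W$ is \emph{$\e$-good} if:
\begin{enumerate}
\item $\|F'-F\|_{C^3(W)}\le\e^2$;
\item $T$ is $F'$-minimizing in $W$, has no boundary in $W$, and lies in $\{|y|\le\Lambda/2\}$;
\item over $A$, the chain $T$ is a positively oriented $C^1$ graph of multiplicity one, within $\delta_0$ in $C^1$ of some $u_z$ with $|z|\le\frac12$;
\item $E(T,B_7)\le\e$.
\end{enumerate}
\end{defn}

The excess is always computed with the unperturbed integrand $F$. In this section, $C$ and $C_1$ depend only on the model of Section \ref{s3}. In particular they do not depend on $\mu$ or $\delta$.

\subsection{Passing to the next scale}
\begin{lem}\label{lstep}
Choose $\mu$ large, then $\delta_0$ small, and then $\e$ small. For every $\e$-good pair $(F',T)$ there is a homothety $H$, within $C\delta_0$ of the identity on $W$, with the following properties.
\begin{enumerate}
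\item For each $i$, the pullback of $(F',T)$ by $HH_i$ is $\e$-good, and the part of $T$ over $HH_i(B_7)$ lies in $HH_i(W)$.
\item Over $H(\ov B_6\setminus\bigcup S_i(B_3))$, the chain $T$ is a smooth graph of multiplicity one and slope at most $C$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $(F_n,T_n)$ be $\e_n$-good with $\e_n\to0$. It suffices to prove the conclusions for large $n$ along a subsequence. The value of $\mu$ is chosen in Step 4, independently of the sequence.

\emph{Step 1: the limit is a model.} The masses are bounded, so we may assume that $T_n\to T$ and that the parameters $z_n$ converge to some $z$. By lower semicontinuity, $E(T,B_7)=0$, and the energies converge. By Lemma \ref{lzero}, $T$ is the graph of a map $u$ with $Du=\Gamma(q)$, $q\in\X_1$.

On $A$ we have $|u-u_z|,|Du-Du_z|\le\delta_0$. For small $\delta_0$, this forces $q\in U_1$ and $|q-(x,z)|\le C\delta_0$. By Lemma \ref{lkorn}(1), $q=(rx+b,\zeta)$ on $A$. Thus
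\[
u=r^{-1}u_\zeta(rx+b)+b'\text{ on }A,\qquad|r-1|+|b|+|b'|+|\zeta-z|\le C\delta_0.
\]
So there is a homothety $H$, within $C\delta_0$ of the identity, such that $H^{-1}_\#T$ agrees with the graph of $u_\zeta$ over an open set. By Lemma \ref{luc}, they agree over $B_{13/2}$.

Replace $T_n$ and $F_n$ by their images under $H^{-1}$. Now $E(T_n,B_6)\le2\e_n$. By Fact \ref{freg}, the supports converge to the graph of $u_\zeta$ over $\ov B_6$, and the convergence is in $C^1$ over compact subsets of $B_{13/2}\setminus K$. This gives (2). By \eqref{self} it also gives all of (1), with parameter $\phi_i(\zeta)$, except for the bound on the excess. Here we use that $HH_i$ is a contraction and that $F$ has constant coefficients, so the pullback does not increase $\|F_n-F\|_{C^3}$.

\emph{Step 2: a weighted estimate on the collar.} Over $\ov A$, let $T_n$ be the graph of $u^n$. Put $q_n=q(Du^n)$ and $R_n=Du^n-\Gamma(q_n)$. Then $q_n\to(x,\zeta)$ uniformly, so $w(q_n)\ge\frac12w(|x|)$ for large $n$. By \eqref{G1},
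\[
\delta\int_Aw|R_n|^2\le2E(T_n,A)\le4\e_n.
\]
Let $\sigma_n=(r_nx+b_n,\zeta_n)$ be given by Lemma \ref{lkorn}(2). Then $\sigma_n\to(x,\zeta)$. Put
\[
u^*=r_n^{-1}u_{\zeta_n}(r_nx+b_n)+b_n',\qquad v=u^n-u^*,
\]
where $b_n'$ is chosen so that $v$ has mean zero on $A_4$. We have $Du^*\in\K$ almost everywhere on $B_5$, and $v\to0$ in $C^1(\ov A)$.

On $A$ we have $|Dv|\le|R_n|+C|q_n-\sigma_n|$. Apply the Poincar\'e inequality on each $A_t$, $2\le t\le4$, and integrate over the levels of $w$. Together with Lemma \ref{lkorn}(2), this gives
\begin{equation}\label{wt}
\delta\int_Aw\,(|v|^2+|Dv|^2)\le C\e_n.
\end{equation}

\emph{Step 3: a cheap sphere.} Put
\[
\Xi(t)=\int_{\partial B_t}(|v|^2+|Dv|^2),\qquad\ov w(t)=\int_2^tw.
\]
Since $\ov w(3)=1$ and $\ov w(5)\ge\mu$, we have $\int_3^5w/\ov w\ge\log\mu$. By \eqref{wt}, $\delta\int_3^5(w/\ov w)\,\ov w\,\Xi\le C\e_n$. Hence some $t\in(3,5)$ satisfies
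\begin{equation}\label{slice}
\delta\,\ov w(t)\,\Xi(t)\le\frac{C\e_n}{\log\mu}.
\end{equation}

\emph{Step 4: the competitor.} On $B_t$, define
\[
\tilde u=u^*+\tilde v,\qquad\tilde v(x)=\frac{(|x|-2)_+}{t-2}\,v\Big(\frac{tx}{|x|}\Big).
\]
Then $\tilde u=u^n$ on $\partial B_t$, and $\int_{\partial B_\rho}|D\tilde v|^2\le C\,\Xi(t)$ for $2<\rho<t$. On $B_2$ we have $G(D\tilde u)=0$. On $B_t\setminus B_2$, the matrix $D\tilde u$ is within $|D\tilde v|$ of $\K$, and it is uniformly close to $Du_\zeta$. So $G(D\tilde u)\le2w|D\tilde v|^2$ there for large $n$. By \eqref{slice},
\[
\delta\int_{B_t}G(D\tilde u)\le C\delta\,\ov w(t)\,\Xi(t)\le\frac{C_1\e_n}{\log\mu}.
\]
Compare $T_n$ over $B_t$ with the graph of $\tilde u$. Both have bounded mass, and $|F_n-F|\le\e_n^2$. Minimality gives
\[
E(T_n,B_t)\le\frac{C_1\e_n}{\log\mu}+O(\e_n^2).
\]
The pullback by $H_i$ has excess $\lambda^{-d}E(T_n,S_i(B_7))\le\lambda^{-d}E(T_n,B_t)$. We choose $\mu$ so that $\log\mu\ge2C_1\lambda^{-d}$. Then this excess is at most $\e_n$ for large $n$.
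\end{proof}

We fix $\mu$, $F$, $\delta_0$ and $\e$ from now on.

\subsection{Iteration}
\begin{lem}\label{lpers}
If $(F',T)$ is $\e$-good, then over $B_5$ the chain $T$ is a Lipschitz graph of multiplicity one. Its singular set over $B_5$ is a Cantor set lying over $\ov B_2$, of Hausdorff dimension strictly between $s$ and $d$.
\end{lem}
\begin{proof}
Iterating Lemma \ref{lstep} gives a homothety $H_\ii$ for every word $\ii$, such that the pullback by $H_\ii$ is $\e$-good. Its ratio lies in $[(\lambda/2)^{|\ii|},(2\lambda)^{|\ii|}]$. The balls $H_{\ii j}(B_7)$, $1\le j\le k$, are disjoint and lie in $H_\ii(B_2)$. Hence
\[
K_T=\bigcap_n\bigcup_{|\ii|=n}H_\ii(\ov B_2)
\]
is a Cantor set.

It is covered by $k^n$ balls of radius at most $2(2\lambda)^n$. These balls are at distance at least $5(\lambda/2)^n$ from each other. The covering, and the measure that gives mass $k^{-n}$ to each of these balls, show that $\dim K_T$ lies between the two middle terms of \eqref{dim}.

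Over $B_5\setminus K_T$, the chain $T$ is the graph of a smooth map $u$ with $|Du|\le C$. Over $H_\ii(B_7)$ it lies in $H_\ii(W)$. So $u$ extends continuously to $K_T$, and its oscillation on $H_\ii(B_4)$ is at most $C$ times the radius of that ball. A segment that enters $H_\ii(B_3)$ from outside $H_\ii(B_4)$ spends a comparable length in $H_\ii(B_4)$. Summing over the words of length $n$ and letting $n\to\infty$ shows that $u$ is Lipschitz. As $K_T$ is a null set, $T$ is the graph of $u$.

By \eqref{rows}, $Du$ oscillates by at least $1$ on every shell $H_\ii(A)$. So $u$ is not $C^1$ near any point of $K_T$. The singular set is therefore the graph of $u$ over $K_T$, which has the same dimension as $K_T$.
\end{proof}

\section{Proofs of the main theorems}\label{s6}
Both proofs end with the following observation.

\begin{fact}\label{fstart}
Let minimizers $T_n$ for integrands $F_n$ converge, together with their energies, to a chain $T$. Suppose that $F_n\to F_\infty$ in $C^3$, with $F_\infty$ elliptic and equal to $F$ on $W$. Suppose that near $\ov W$ the $T_n$ have no boundary and $T$ is the graph of $u_0$. Then $(F_n,T_n)$ restricted to $W$ is $\e$-good for large $n$.
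\end{fact}

Indeed, Fact \ref{freg} gives conditions (2) and (3) of the definition. Lower semicontinuity inside and outside $W$ shows that the energies in $W$ converge to $|B_7|$, which gives (4).

\subsection{Proof of Theorem \ref{t2}}
Let $T_0$ be the graph of $u_0$ over $B_8$. Its boundary is a smooth sphere. Take constant coefficient integrands $F_n\to F$, and embeddings that converge in $C^1$ to $\partial T_0$. Let $T_n$ be any corresponding minimizers. It suffices to prove the conclusion along a subsequence.

Adding a thin cylinder to $T_0$ gives $\limsup\FF_n(T_n)\le|B_8|$. By minimality and the lower density bound, the supports stay bounded. So a subsequence converges to a chain $T$ with $\partial T=\partial T_0$ and $\FF(T)\le|B_8|$.

Add to $T$ the graph of $u_0$ over $B_9\setminus B_8$. The result has zero excess over $B_9$, and $T$ has no mass outside $B_8\times\R^c$. By Lemmas \ref{lzero} and \ref{luc}, $T=T_0$. In particular the energies converge. Now Fact \ref{fstart} and Lemma \ref{lpers} apply. The nearby integrands are elliptic by Lemma \ref{lell}. \qed

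\subsection{Adding the singular set to a representative}
Let $N$ be a connected embedded representative of $[\Sigma]$. Identify a tubular neighborhood $U$ of $N$ with the normal bundle, and let $\Pi:U\to N$ be the projection. Choose a disc $B_{10}\subset N$, and identify $\Pi^{-1}(B_{10})$ with $B_{10}\times\R^c$.

Let $\Sigma$ be the graph of a section that equals $u_0$ over $B_9$, is smooth outside $\ov B_1$, and is compactly supported in $B_{10}$. It represents $[\Sigma]$. Give $N$ a metric that is Euclidean on $B_9$, and let $J$ now denote the Jacobian of $\Pi$.

Over $N\setminus\ov B_1$, choose a metric on $U$ for which $\Pi$ is a Riemannian submersion and $\Sigma$ is horizontal. Its area integrand $F_1$ satisfies $F_1\ge J$, with equality on the tangent planes of $\Sigma$. Let $\beta\ge0$ be smooth and vanish exactly on $\Sigma$. Let $\psi\in C_c^\infty(B_9;[0,1])$ equal $1$ exactly on $\ov B_8$. On $U$, put
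\[
F_2=\psi F+(1-\psi)(1+\beta)F_1.
\]
This integrand is elliptic on compact sets, and $F_2\ge J$. Equality holds on the tangent planes of $\Sigma$. Over $N\setminus\ov B_8$, equality can hold only at points of $\Sigma$.

Choose open disc subbundles $U'\Subset U''\Subset U$ with $\Sigma\cup\ov W\subset U'$. Extend $F_2$ from $\ov{U''}$ to an elliptic integrand on $M$. Put $F_M=\gamma F_2$, where $\gamma\ge1$ is smooth, equals $1$ on $U'$, and equals a large constant $\gamma_0$ on a fixed neighborhood of $M\setminus U''$.

\begin{lem}\label{luniq}
For large $\gamma_0$, every $F_M$-minimizer in $[\Sigma]$ is $\Sigma$ or $-\Sigma$.
\end{lem}
\begin{proof}
The chain $\Sigma$ has energy $\operatorname{vol}(N)$. If a minimizer $T$ had a point outside $U''$, the lower density bound for $F_2$ would give it energy at least $\gamma_0/C$. So $T$ lies in $U''$.

Then $T$ is homologous in $U$ to $mN$ for some coefficient $m$, and $m\ne0$ because $[\Sigma]\ne0$. Since $F_M\ge J$, the energy of $T$ is at least $|m|\operatorname{vol}(N)$. Hence $m=\pm1$, and $F_2=J$ on almost every tangent plane of $T$. Reversing the orientation if necessary, we take $m=1$. Then $T=\Sigma$ over $N\setminus\ov B_8$, and $E(T,B_9)=0$. Lemmas \ref{lzero} and \ref{luc} give $T=\Sigma$.
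\end{proof}

\subsection{Proof of Theorem \ref{t1}}
Let $F_n\to F_M$ in $C^3$, and let $T_n$ be any $F_n$-minimizers in $[\Sigma]$. Along a subsequence they converge, with their energies, to an $F_M$-minimizer in $[\Sigma]$. After a change of sign, this limit is $\Sigma$ by Lemma \ref{luniq}.

By Fact \ref{freg}, for large $n$ the chain $T_n$ lies near $\Sigma$, and is a smooth submanifold of multiplicity one over $N\setminus B_3$. Over $B_5$ it is described by Fact \ref{fstart} and Lemma \ref{lpers}. So the conclusion holds on a neighborhood of $F_M$. \qed

\section{Conclusions and remarks}\label{s7}
Theorems \ref{t1} and \ref{t2} and Corollary \ref{c} answer Question \ref{q} in all codimensions $c\ge c_0(d)$.

\subsection{About tangent cones}
No blow-up at a point of our Cantor sets is a cone. Indeed, after a homothety, every such blow-up is centered over $\ov B_2$, and its slope is within $\delta_0$ of some $Du_z$ on $A$. The slope of a conical graph is constant along rays from the vertex. By \eqref{rows}, $Du_z$ varies by at least $1$ along each such ray inside $A$. Thus the absence of tangent cones also persists, and also occurs for real analytic data.

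\subsection{About the integrands}
For fixed $d$ and $c$, the open set of integrands depends on $s$, and we have no uniform control of its ellipticity constants as $s\to d$. Our results therefore do not exclude a dimension bound less than $d$ that depends on those constants. They also say nothing about integrands close to area.

\subsection{About the codimension}
The number $c_0(d)$ is large, and we have made no attempt to optimize it. By \cite{SSA}, the theorems are false for $c=1$. Our method needs a Gauss image of high codimension, so it does not decide the following.

\begin{ques}
What is the least codimension in which singular sets of dimension greater than $d-2$ can persist? Can this happen for surfaces in $\R^4$?
\end{ques}

\end{document}
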